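\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bG}{\mathbf G}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Irreducibility of torsion loci]{Irreducibility theorems for torsion
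loci and for covers of abelian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P$ be a section of an elliptic scheme over a complex variety $S$, and
suppose that the resulting pointed elliptic curves vary with two moduli. We
show that for all large $n$, the irreducible components of the locus where $P$
has order $n$ correspond to the orbits of the monodromy group of the logarithm
of $P$. In particular, their number is bounded, and the locus is irreducible
if the monodromy group is maximal. We deduce this from a proof, over complex
function fields, of Zannier's conjecture on covers of abelian varieties: if $A$
has no isotrivial factor, then on a ramified cover of $A$ the points that lie
above torsion points and are defined over the torsion field of $A$ are not
Zariski dense.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{intro}

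Let $S$ be a smooth, irreducible complex variety, let $\cE\to S$ be an elliptic
scheme, and let $P$ be a non-torsion section of $\cE$. For $n\geq 1$, let
\[
Z_n=\{s\in S : P(s)\text{ has exact order }n\}.
\]
This is a hypersurface in $S$, possibly empty. It is the support of the
primitive part of the $n$th term in the elliptic divisibility sequence of $P$.
We are interested in how $Z_n$ decomposes into irreducible components.

When $S$ is a curve, $Z_n$ is a finite set, typically with about $n^2$
elements \cite{CDMZ}, and only irreducibility over a field of definition is at
issue. That question was studied by Ingram, Mah\'e, Silverman, Stange and
Streng \cite{IMSSS}. When $S$ has larger dimension one can hope for geometric
irreducibility. For algebraic tori, statements of this kind follow from
Zannier's toric Bertini theorem \cite{Zannier} and its extension in
\cite{FMZ}. For elliptic schemes, Duryev \cite{Duryev} determined the
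components in several cases that arise from Teichm\"uller curves in genus two.

Behind the toric results lies a theorem of Dvornicich and Zannier \cite{DZ}. It
says that a cover of a torus is birational to an isogeny if it has a Zariski
dense set of cyclotomic points above torsion points. Zannier \cite{Zannier}
conjectured that the same is true for an abelian variety over a number field,
with the cyclotomic field replaced by the field generated by all torsion
points. Hilbert irreducibility theorems are known for ramified covers of
abelian varieties over finitely generated fields \cite{CDJLZ} and over certain
torsion fields \cite{BFP}, but they do not control the fibers above torsion
points. In this paper we prove Zannier's statement over complex function
fields, and use it to find the components of $Z_n$ for all large $n$.

We need some notation. We say that $(\cE,P)$ has \emph{maximal variation} if
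the map from $S$ to the moduli surface of elliptic curves with a marked point
is dominant. On the universal cover of $S$, choose a basis $\omega_1,\omega_2$
of the periods of $\cE$ and a logarithm $b_1\omega_1+b_2\omega_2$ of $P$, with
$b_1,b_2$ real. The fundamental group of $S$ transforms the \emph{Betti
coordinates} $(b_1,b_2)$ through a group of affine maps
\[
\Pi\subseteq \Z^2\rtimes\SL_2(\Z).
\]
Let $Q_n$ be the set of vectors in $\Q^2$ of exact order $n$ modulo $\Z^2$. The
Betti coordinates are locally constant on $Z_n$, so every irreducible component
of $Z_n$ determines an orbit of $\Pi$ on $Q_n$. Our first theorem says that
there are no other invariants.

\begin{thm}\label{loci-theorem}
Suppose that $(\cE,P)$ has maximal variation. Then $\Pi$ has finite index in
$\Z^2\rtimes\SL_2(\Z)$, and for all sufficiently large $n$ the map
\[
\{\text{irreducible components of }Z_n\}\longrightarrow \Pi\backslash Q_n
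\]
is a bijection. In particular, for such $n$ the number of components is at most
the index of $\Pi$, and $Z_n$ is irreducible if $\Pi=\Z^2\rtimes\SL_2(\Z)$.
\end{thm}

For the rest of the paper, $K$ is the function field of a smooth, irreducible
complex variety $B$, and $A$ is an abelian variety over $K$. We say that $A$
has \emph{no isotrivial factor} if no nonzero quotient of $A_{\Kbar}$ can be
defined over $\C$. A \emph{cover} of $A$ is a finite surjective morphism
$\pi\colon X\to A$ with $X$ normal and geometrically irreducible. We call the
cover \emph{primitive} if, over $\Kbar$, it does not factor through an \'etale
cover of $A$ of degree greater than $1$.

\begin{thm}\label{main-theorem}
Suppose that $A$ has no isotrivial factor, and let $\pi\colon X\to A$ be a
cover. If the set
\[
\{x\in X(K(A_\tors)) : \pi(x)\in A_\tors\}
\]
is Zariski dense in $X$, then $\pi$ is \'etale.
\end{thm}

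Theorem~\ref{loci-theorem} is deduced from the following consequence of
Theorem~\ref{main-theorem}.

\begin{thm}\label{hit-theorem}
Suppose that $A$ has no isotrivial factor, and let $\pi\colon X\to A$ be a
primitive cover. Then $\pi^{-1}(t)$ is irreducible over $K(A_\tors)$ for all
$t\in A_\tors$ outside a proper Zariski closed subset of $A$.
\end{thm}

Neither hypothesis of Theorem~\ref{hit-theorem} can be removed (see
Proposition~\ref{necessary}). The proofs consist in showing that the Galois
group of a fiber contains the inertia groups of the cover. By specialization
and equidistribution, it is enough to find a given inertia group at the points
of some small open set (Section~\ref{density}). If the branch component is not
a torsion coset, then torsion points cross it transversally, and the inertia
group appears as ramification (Section~\ref{Galois}). If it is a torsion coset,
then no such crossing is available. In that case we use a relation among six
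elementary matrices over $\Z[1/p]$ (Section~\ref{powers}).

\begin{rem}
Extending constants to $\C$, we see that Theorems~\ref{main-theorem}
and~\ref{hit-theorem} also hold over any finitely generated field of
characteristic $0$, provided that no nonzero geometric quotient of $A$ can be
defined over $\Qbar$. We do not prove Zannier's original conjecture over number
fields. Our arguments also give no explicit bound for the exceptional $n$ in
Theorem~\ref{loci-theorem}.
\end{rem}

\section{The Betti foliation}\label{betti}

In this section we recall the topology of abelian schemes and fix our
conventions for models. See \cite{CDMZ,UU} for background, and for the use of
the Betti foliation in transversality questions.

Let $\cA\to B$ be an abelian scheme and let $b\in B$. Over a small ball around
$b$, the family $\cA$ is canonically trivial as a real analytic family of real
tori. The constant sections of these trivializations are holomorphic, and they
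patch together to form the leaves of the \emph{Betti foliation}. Following the
leaves gives the linear monodromy action of $\Gamma=\pi_1(B,b)$ on the torus
$\cA_b$. The closure in $\cA$ of a torsion point of the generic fiber is a
leaf, and is finite \'etale over $B$. We call a subset of $\cA$ \emph{flat} if
it is a union of leaves.

Let $\pi\colon Y\to A$ be a cover, and let $D\subset A$ be a divisor containing
its branch locus. After shrinking $B$ we may assume that $A$ extends to an
abelian scheme $\cA$, that the closure $\cD$ of $D$ contains no fiber of $\cA$,
and that $\pi$ extends to a finite \'etale map $\cY\to\cA\setminus\cD$. We call
these data a \emph{model} of $\pi$.

A point $y\in Y(\Kbar)$ is \emph{special} if $\pi(y)$ is a torsion point
outside $D$. The closure in $\cY$ of a special point is \'etale over $B$. If
$\Sigma$ is a set of special points, we write $\Sigma_b$ for the set of points
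of $\cY_b$ that lie on the closure of some point of $\Sigma$.

Let $\gamma$ be a piecewise real analytic path in $B$ from $b$ to $b'$, and let
$y\in\cY_b$. If the lift of $\gamma$ to the leaf through $\pi(y)$ avoids $\cD$,
we lift it further to $\cY$, starting at $y$, and denote the endpoint by
$\gamma\cdot y$. The part of $\cD$ above $\gamma$ is compact, of real dimension
at most $2\dim A-1$. Hence $y\mapsto\gamma\cdot y$ is a homeomorphism between
dense open subsets of $\cY_b$ and $\cY_{b'}$, and it takes points of $\Sigma_b$
to points of $\Sigma_{b'}$. In particular,
\begin{equation}\label{transport}
\Sigma_b\text{ is dense in }\cY_b\text{ for one }b
\quad\Longrightarrow\quad
\Sigma_b\text{ is dense in }\cY_b\text{ for every }b.
\end{equation}
Here and below, ``dense'' without qualification refers to the complex topology.

A \emph{torsion coset} is a translate of an abelian subvariety by a torsion
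point. We will often use Raynaud's theorem \cite{Raynaud} that in
characteristic $0$, the Zariski closure of a set of torsion points is a finite
union of torsion cosets. The following lemma is a special case of known results
on flat subvarieties (see \cite{GH}). We include a short proof.

\begin{lem}\label{flat}
Suppose that $A$ has no isotrivial factor. Let $D\subset A$ be a geometrically
irreducible divisor whose closure in $\cA$ is flat. Then $D$ is a torsion
coset.
\end{lem}

\begin{proof}
Dividing by the identity component of the stabilizer of $D$, we may assume that
$D$ is ample. Let $g=\dim A$, and let $Z$ be a proper closed subset of $D$. For
general $t_1,\dots,t_{g-1}\in A$, the intersection
\[
D\cap (D+t_1)\cap\dots\cap(D+t_{g-1})
\]
is finite, nonempty and disjoint from $Z$. We may take the $t_i$ to be torsion.
Let $x$ be a point of the intersection, and extend $K$ so that $x$ and the
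$t_i$ are rational. The intersection of the closures of these $g$ divisors is
flat. After shrinking $B$, the section $x$ is one of its connected components,
and is therefore a leaf. So $x(b)$ is fixed by $\Gamma$.

Since $A$ has no isotrivial factor, the theorem of the fixed part
\cite[\S4.1]{Deligne} gives $H_1(\cA_b,\R)^\Gamma=0$. Thus $\Gamma$ fixes only a
finite subgroup of $\cA_b$, and $x$ is torsion. We have shown that torsion
points are Zariski dense in $D$, and Raynaud's theorem applies.
\end{proof}

\section{Necessary conditions}

The hypotheses of Theorems~\ref{main-theorem} and~\ref{hit-theorem} do not
change under finite extensions of $K$. The next proposition shows that they are
the weakest hypotheses on $A$ and $\pi$ with this property. Note that abelian
varieties that are isogenous over $K$ have the same torsion field.

\begin{prop}\label{necessary}
The following hold after a finite extension of $K$.
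\begin{enumerate}
\item[(a)] If $A$ has an isotrivial factor, then $A$ has a ramified cover on
which all points above $A_\tors$ are defined over $K(A_\tors)$.
\item[(b)] If a cover of $A$ is not primitive, then its fibers above torsion
points are all reducible over $K(A_\tors)$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (a) there is a surjection with connected kernel from $A$ to a nonzero
constant abelian variety $A_0$. Pull back a ramified cover $X_0\to A_0$ defined
over $\C$, and observe that the points of $X_0$ above torsion points are
defined over $\C$. In case (b) the cover factors through an isogeny $A'\to A$
of degree greater than $1$, and all points of $A'$ above $A_\tors$ are defined
over $K(A_\tors)$.
\end{proof}

\section{Specialization and Equidistribution}\label{density}

The arithmetic input to our proofs is the following proposition. It combines
specialization to a number field with the equidistribution of small points,
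which originates in work of Szpiro, Ullmo and Zhang \cite{SUZ}. It is important
that we apply equidistribution on the cover, and not on $A$.

\begin{prop}\label{dense}
Let $\pi\colon Y\to A$ be a cover with a model over $B$, and suppose that $A$,
$Y$, $\pi$ and $D$ are defined over a finitely generated subfield $K_0$ of $K$.
Let $\Sigma$ be a Zariski dense set of special points that is stable under
$\Gal(\Kbar_0/K_0)$. Then $\Sigma_b$ is dense in $\cY_b$ for every $b\in B$.
\end{prop}

\begin{proof}
Write $K_0$ as the function field of a smooth, geometrically irreducible
variety $B_0$ over a number field $k_0\subset\C$. Shrinking $B_0$, we may spread
$A$ out to an abelian scheme, and $Y$ to a finite surjective scheme over it with
geometrically integral fibers, so that the part outside the closure of $D$ is a
model over $B_0$. Over a dense open subset of $B$, the given model and the sets
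$\Sigma_b$ are pulled back from $B_0$. By \eqref{transport}, applied to both
$B$ and $B_0(\C)$, it suffices to prove the density above a single point of
$B_0(\C)$.

By \cite[Corollary 1.5]{Noot}, there is a point $\beta\in B_0(\Qbar)$ at which
specialization is an isomorphism of geometric endomorphism rings. Every abelian
subvariety of $A_\beta$ is the image of an endomorphism, so it is the
specialization of an abelian subvariety of $A$. Specialization is also a
bijection on torsion points. By Raynaud's theorem, the specialization of
$\pi(\Sigma)$ is therefore Zariski dense in $A_\beta$. It follows that
$\Sigma_\beta$ is Zariski dense in $Y_\beta$. It is also stable under
$\Gal(\Qbar/k_0(\beta))$.

Let $\overline L$ be a symmetric ample line bundle on $A_\beta$ with its
canonical adelic metric. Then $\pi^*\overline L$ is ample and semipositive, and
both $Y_\beta$ and the points of $\Sigma_\beta$ have height $0$ with respect to
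it. Choose a sequence in $\Sigma_\beta$ that has only finitely many terms in
each proper subvariety. Yuan's theorem \cite[Theorem 3.1]{Yuan} states that if
the heights along such a sequence tend to the height of the variety, then the
Galois orbits equidistribute with respect to the normalized curvature measure.
In our case this measure is the pullback of the Haar measure of $A_\beta(\C)$,
which gives positive mass to every nonempty open set. Hence $\Sigma_\beta$ is
dense.
\end{proof}

\section{Ramification and Galois theory}\label{Galois}

In this section $\pi\colon Y\to A$ is a Galois cover with group $G$, by which
we mean that $G$ acts on $Y$ over $K$ with quotient $A$. We fix a model. For a
special point $y$, let
\[
H_y=\{g\in G: gy\text{ is conjugate to }y\text{ over }K(A_\tors)\}.
\]
This is a subgroup of $G$, isomorphic to the Galois group over $K(A_\tors)$ of
the fiber through $y$. For a subgroup $H$ of $G$, we have $H_y\subseteq H$ if
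and only if the image of $y$ in $Y/H$ is defined over $K(A_\tors)$.

\begin{defn}
Let $\Sigma(H)$ be the set of special points $y$ with $H_y\subseteq H$. We say
that $H$ is \emph{persistent} if $\Sigma(H)$ is Zariski dense in $Y$.
\end{defn}

Choose a finitely generated field $k\subset\C$ over which $B$, the model and
the action of $G$ are defined, and put $K_0=k(B)$.

\begin{lem}\label{stable}
The set $\Sigma(H)$ is stable under $\Gal(\Kbar_0/K_0)$.
\end{lem}

\begin{proof}
Let $\sigma\in\Gal(\Kbar_0/K_0)$, and extend $\sigma|_{\overline k}$ to an
automorphism of $\C$. The fields $\C$ and $\Kbar_0$ are linearly disjoint over
$\overline k$, so the two automorphisms have a common extension to $\Kbar$.
This extension preserves $K$ and $K(A_\tors)$, and it commutes with $G$.
Therefore $H_{\sigma y}=H_y$.
\end{proof}

\begin{lem}\label{loops}
Let $y\in\Sigma(H)_b$. There is an integer $N\geq1$ with the following
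property. If $\gamma$ is a loop at $b$ that acts trivially on $\cA_b[N]$, and
if $\gamma\cdot y$ is defined, then $\gamma\cdot y\in Hy$.
\end{lem}

\begin{proof}
Say that $y$ lies on the closure of $y_0\in\Sigma(H)$. Choose $N$ so that the
image $x_0$ of $y_0$ in $Y/H$ is defined over $K(A[N])$. Let $\cT$ be the
closure of $\pi(y_0)$ in $\cA\setminus\cD$, and let $\cT'$ be the closure of
$x_0$ in $\cY/H$. The normalization $\cT_N$ of $\cT$ in $K(A[N])$ is a finite
\'etale Galois cover of $\cT$ that factors through $\cT'$. It is an open subset
of the cover of $B$ that trivializes $\cA[N]$. So the lift of $\gamma$ to $\cT$
is a loop whose lifts to $\cT_N$, and hence to $\cT'$, are closed.
\end{proof}

\begin{prop}\label{transverse}
Suppose that $A$ has no isotrivial factor and that $H$ is persistent. Let $D_1$
be a geometrically irreducible component of $D$ that is not a torsion coset.
Then $H$ contains the inertia group of every prime divisor of $Y$ above $D_1$.
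\end{prop}

\begin{proof}
Let $\cD_1$ be the closure of $D_1$. Suppose that the foliation is tangent to
$\cD_1$ at every point of $\cD_1$ where $\cD$ is smooth. Then the leaves through
these points lie in $\cD_1$, first locally and then globally because they are
holomorphic. Taking the closure, we find that $\cD_1$ is flat, contrary to
Lemma~\ref{flat}. So there is a smooth point $a$ of $\cD$ on $\cD_1$ at which
the leaf is transverse to $\cD$.

Let $R$ be a prime divisor above $\cD_1$ in the normalization of $\cA$ in $Y$,
and let $r\in R$ lie above $a$. In suitable charts at $r$ and $a$, the cover is
$(z_1,z_2,\dots)\mapsto(z_1^e,z_2,\dots)$, and the inertia group of $R$ acts by
multiplying $z_1$ by the $e$th roots of unity. Let $b$ be the image of $a$ in
$B$. By Lemma~\ref{stable} and Proposition~\ref{dense}, there are points
$y\in\Sigma(H)_b$ arbitrarily close to $r$.

For such a point, the leaf through $\pi(y)$ crosses $\cD$ transversally near
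$a$. So it contains a small loop at $\pi(y)$ that stays in the chart and winds
once around $\cD$. The projection $\gamma$ of this loop is contractible in $B$,
and $\gamma\cdot y=gy$ for a generator $g$ of the inertia group of $R$.
Lemma~\ref{loops} gives $g\in H$.
\end{proof}

\section{Powers of an elliptic curve}\label{powers}

We now turn to covers that are branched only along torsion cosets. This section
is devoted to the following case.

\begin{prop}\label{power-prop}
Let $E$ be a non-isotrivial elliptic curve over $K$, and let
$\pi\colon Y\to E^k$ be a primitive Galois cover with group $G$ whose branch
locus is a union of torsion cosets. Then $G$ is the only persistent subgroup.
Consequently, the fiber $\pi^{-1}(t)$ has Galois group $G$ over $K(E_\tors)$
for all torsion points $t$ outside a proper closed subset of $E^k$.
\end{prop}

Two ideas in the proof are borrowed. Horizontal and vertical twists are the
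standard tool for studying orbits of square-tiled surfaces; see
\cite{HL,Duryev}. The use of relations in $\SL_2(\Z[1/p])$ to produce elements
of congruence subgroups goes back to Behr and Mennicke \cite{BM}.

Put $A=E^k$. Since $E$ has no complex multiplication, the homomorphisms
$A\to E$ are the linear forms $\varphi\in\Z^k$. So we may take
\[
D=\bigcup_{\varphi\in\Phi}\{t\in A: m\varphi(t)=0\},
\]
where $m\geq1$ and $\Phi$ is a finite set of pairwise non-proportional
primitive vectors. A persistent subgroup remains persistent over a finite
extension of $K$, so we may assume that $E[m]$ is rational. Fix a model and a
point $b\in B$. As $\cD$ is flat, $\Gamma$ acts on all of $\cY_b$, and this
action commutes with $G$.

A basis of periods identifies $\cA_b$ with $(\R/\Z)^k\times(\R/\Z)^k$. We write
its points, and those of its universal cover, as $z=(z',z'')$. The group
$\Gamma$ acts through a subgroup of $\SL_2(\Z)$, which has finite index because
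the $j$-invariant of $E$ is not constant. Put
\[
u(s)z=(z'+sz'',z''),\qquad v(s)z=(z',z''+sz').
\]
Call an element $h$ of $\R^k$ or $(\R/\Z)^k$ \emph{regular} if
$\varphi(h)\notin\frac1m\Z$ for all $\varphi\in\Phi$. If $z''$ is regular, the
torus $(\R/\Z)^k\times\{z''\}$ avoids $\cD_b$. The translations of this torus
then lift to an action of $\R^k$ on its preimage in $\cY_b$. We call these maps
\emph{horizontal slides}, and define \emph{vertical slides} in the same way.

\begin{lem}\label{slides}
There are a positive multiple $M$ of $m$ and elements $U,V\in\Gamma$, acting on
$\cA_b$ as $u(M)$ and $v(M)$, with the following property. Let $r\in\Z$, let
$z''\in(\R/\Z)^k$ be regular, and let $\omega\in\R^k$ be any lift of $rz''$.
Then $U^r$ acts above $(\R/\Z)^k\times\{z''\}$ as the horizontal slide by
$M\omega$. The same holds for $V$ and vertical slides.
\end{lem}

\begin{proof}
Choose $\gamma\in\Gamma$ acting as $u(M_0)$ for some $M_0\geq1$. Above the torus
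in question, $\gamma$ covers a translation, so it commutes with slides. It
differs from the slide by $M_0$ times a lift of $z''$ by a map that preserves
the fibers and commutes with $G$. Since the fibers are $G$-torsors, any such
map has order dividing $|G|$. For the same reason, slides by vectors in
$|G|\Z^k$ are trivial. So we may take $U=\gamma^{M/M_0}$ for any $M$ divisible
by $m|G|M_0$. The same argument applies to $V$, and we choose a common $M$.
\end{proof}

Let $p=1+2M^2j$ be a prime, with $j\geq1$, and put
\[
(s_1,\dots,s_6)=\Bigl(\frac{2Mj}{p},\,-Mp,\,-\frac{Mj}{p},\,2M,\,-Mj,\,-M\Bigr).
\]
Define matrices by $g_0=1$, by $g_i=u(s_i)g_{i-1}$ for odd $i$, and by
$g_i=v(s_i)g_{i-1}$ for even $i$. Let $\ell_0=(1,0)$ and $\ell_1=(0,1)$, and set
$\ell_{i+1}=\ell_{i-1}+s_i\ell_i$. The $i$th step keeps the row $\ell_i$ and
replaces the row $\ell_{i-1}$ by $\ell_{i+1}$. We compute
\begin{equation}\label{rows}
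\begin{aligned}
\ell_2&=(1,\,2Mj/p), & \ell_3&=(-Mp,\,1-2M^2j), & \ell_4&=(1+M^2j,\,Mj),\\
\ell_5&=(M,1), & \ell_6&=(1,0), & \ell_7&=(0,1).
\end{aligned}
\end{equation}
Thus $g_6=1$. Note also that the matrices $pg_i$ and the rows
$(ps_i/M)\ell_i$ have integer entries.

For $\xi,\zeta\in\R^k\times\R^k$, let $\Theta(\xi,\zeta)$ be the closed hexagon
with vertices $\xi+g_i\zeta$ for $0\leq i\leq 6$. Its odd edges are horizontal
and its even edges are vertical. The coordinate that stays constant along the
$i$th edge is
\[
h_i=\begin{cases}\xi''+\ell_i(\zeta)& i\text{ odd},\\
\xi'+\ell_i(\zeta)& i\text{ even},\end{cases}
\]
where a row $(\alpha',\alpha'')$ sends $\zeta$ to
$\alpha'\zeta'+\alpha''\zeta''$. We call the hexagon \emph{regular} if
$h_1,\dots,h_6$ are regular. In that case its image in $\cA_b$ avoids $\cD_b$.

Every torsion point $t$ can be written uniquely as $t=x+pw$, where the order of
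$x$ is a power of $p$ and the order of $w$ is prime to $p$.

\begin{lem}\label{hexagon}
Let $y\in\Sigma(H)_b$, and write $\pi(y)=x+pw$ as above. Let $\xi$ be a lift of
$x$, and let $\zeta$ be $p$ times a lift of $w$. If $\Theta(\xi,\zeta)$ is
regular, then its lift to $\cY_b$ starting at $y$ ends in $Hy$.
\end{lem}

\begin{proof}
Let $N$ be as in Lemma~\ref{loops}. We may assume that $N$ is a multiple of the
order of $\pi(y)$. Write $N=p^aN'$ with $p\nmid N'$, and choose integers $r_i$
with
\[
r_i\equiv s_i/M\pmod{N'},\qquad r_i\equiv0\pmod{p^a}.
\]
Let $\gamma=V^{r_6}U^{r_5}V^{r_4}U^{r_3}V^{r_2}U^{r_1}$. Modulo $N'$ it acts as
$g_6=1$, and modulo $p^a$ each factor acts trivially. Hence
$\gamma\cdot y\in Hy$.

The first $i$ factors of $\gamma$ take $\pi(y)$ to $x+(pg_i)w$, which is the
image of the vertex $\xi+g_i\zeta$. Moreover
\[
r_ih_i\equiv \bigl((ps_i/M)\ell_i\bigr)(w)\equiv (s_i/M)\,\ell_i(\zeta)
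\pmod{\Z^k}.
\]
By Lemma~\ref{slides}, the $i$th factor acts as the slide by
$s_i\ell_i(\zeta)$. This is the slide along the $i$th edge, so $\gamma\cdot y$
is the endpoint of the lifted hexagon.
\end{proof}

The next lemma shows that hexagons detect ramification.

\begin{lem}\label{corner}
Let $\varphi\in\Phi$. Let $L_1,L_2$ be linear subspaces of $\R^k$ such that
$L_1+L_2=\R^k$ and $\varphi|_{L_2}\neq0$, and let $\Omega$ be a translate of
$L_1^2\times L_2^2$ in the space of pairs $(\xi,\zeta)$. Suppose that a
covering of $\cA_b\setminus\cD_b$ has trivial monodromy along every regular
hexagon $\Theta(\xi,\zeta)$ with $(\xi,\zeta)\in\Omega$. Then it is unramified
along $\{m\varphi=0\}$.
\end{lem}

\begin{proof}
A component of $\{m\varphi=0\}$ is given by $\varphi(z)\equiv c\pmod{\Z^2}$,
with $c\in\frac1m\Z^2$. We first find $(\xi,\zeta)\in\Omega$ such that
\begin{enumerate}
\item[(a)] $\varphi(\xi+\zeta)\equiv c\pmod{\Z^2}$;
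\item[(b)] $\lambda:=s_1\varphi(\zeta'')\notin\frac1m\Z$;
\item[(c)] $\psi(h_i)\notin\frac1m\Z$ for all $i$ and all
$\psi\in\Phi\setminus\{\varphi\}$.
\end{enumerate}
Choose $\eta\in L_2$ with $\varphi(\eta)=1$. Adding multiples of $\eta$ to
$\zeta'$ and $\zeta''$, we obtain (a). Adding $\eta$ to $\zeta''$ preserves (a)
and changes $\lambda$ by $s_1$. Since $s_1\notin\frac1m\Z$, we can also obtain
(b).

We get (c) from a small perturbation that fixes $\varphi(\xi+\zeta)$, provided
that no $\psi(h_i)$ is constant under such perturbations. Suppose that
$\psi(h_i)$ is constant, with $i$ odd. Then its linear part on
$L_1^2\times L_2^2$ has the form
$\kappa'\varphi(\xi'+\zeta')+\kappa''\varphi(\xi''+\zeta'')$. Writing
$\ell_i=(\alpha',\alpha'')$, we get
\[
\kappa'\varphi=0,\ \ \psi=\kappa''\varphi\ \text{ on }L_1;
\qquad
\alpha'\psi=\kappa'\varphi,\ \ \alpha''\psi=\kappa''\varphi\ \text{ on }L_2.
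\]
If $\varphi$ vanishes on $L_1$, then so does $\psi$, and since $\ell_i\neq0$ we
see that $\psi$ is proportional to $\varphi$. Otherwise $\kappa'=0$. If $i=1$,
then $\psi=\kappa''\varphi$ on both subspaces. If $i=3$ or $5$, then
$\alpha'\neq0$, so $\psi$ vanishes on $L_2$; this forces $\kappa''=0$ and
$\psi=0$. Each case contradicts the choice of $\Phi$. The argument for even $i$
is symmetric, because $\ell_6=(1,0)$ and the second entries of $\ell_2$ and
$\ell_4$ are nonzero.

Now let $\Theta_{\mu,\nu}=\Theta(\xi,\zeta+(\mu\eta,\nu\eta))$ for small real
$\mu,\nu$. Condition (c) continues to hold, and $\varphi(h_i)$ changes by
$\ell_i(\mu,\nu)$. By \eqref{rows}, the first entries of
$\ell_2,\dots,\ell_6$ are nonzero. So we may choose a small $\epsilon>0$, and
then a much smaller $\delta>0$, such that $h_2,\dots,h_6$ are regular whenever
$\mu=\pm\epsilon$ and $|\nu|\leq\delta$. The four hexagons
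$\Theta_{\pm\epsilon,\pm\delta}$ are then regular.

The first edges of the hexagons are parametrized by the map
\[
[-\epsilon,\epsilon]\times[-\delta,\delta]\times[0,1]\to\cA_b,\qquad
(\mu,\nu,\tau)\mapsto \xi+u(\tau s_1)\bigl(\zeta+(\mu\eta,\nu\eta)\bigr).
\]
The preimage of $\cD_b$ in this box is given by $\nu=0$ and
$\mu+\tau\lambda\in\frac1m\Z$. By (b), for small $\epsilon$ it avoids the three
faces $\nu=\pm\delta$ and $\tau=1$. It meets the face $\tau=0$ only at the
center, and the boundary of that face maps to a small loop that goes once
around our component.

Fix $\mu=\pm\epsilon$ and let $\nu$ run from $-\delta$ to $\delta$. The last
five edges of $\Theta_{\mu,\nu}$ avoid $\cD_b$ throughout, and the hexagons at
both ends have trivial monodromy. Hence the boundaries of the two faces
$\mu=\pm\epsilon$ have trivial monodromy. The same is true of the three faces
that avoid $\cD_b$. Within the $1$-skeleton of a box, the boundary of one face
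is a product of conjugates of the boundaries of the other five. So the boundary
of the face $\tau=0$ has trivial monodromy, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{power-prop}]
Let $H$ be persistent, and let $H_0$ be the intersection of its conjugates.
Since $\pi$ is primitive, it suffices by purity of the branch locus to show
that $Y/H_0\to A$ is unramified along $\{m\varphi=0\}$ for each
$\varphi\in\Phi$. This can be checked on the fiber above $b$.

For a prime $p\equiv1\pmod{2M^2}$, let $\Sigma_p\subset Y\times A\times A$ be
the set of triples $(y,x,w)$ such that $y\in\Sigma(H)$ and $\pi(y)=x+pw$ is the
decomposition above. We claim that for some $p$, the Zariski closure of
$\Sigma_p$ has a component $Z$ that dominates $Y$ and on which $\varphi(w)$ is
not constant. If this fails for $p$, then the prime-to-$p$ part of the order of
$\varphi(\pi(y))$ is bounded, for $y\in\Sigma(H)$ outside a proper closed
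subset. If it fails for two primes, then the order itself is bounded there,
which contradicts the persistence of $H$. This proves the claim.

Let $W$ be the image of $Z$ in $A\times A$. It is a torsion coset by Raynaud's
theorem. Suppose that $\alpha(x)+\beta(w)$ is constant on $W$, where
$\alpha,\beta\in\Z^k$. On the points of $\Sigma_p\cap Z$, the two summands are
the $p$-part and the prime-to-$p$ part of this constant, so each summand is
constant on $W$. Therefore $W=W_1\times W_2$ for torsion cosets $W_1,W_2$ in
$A$. Their fibers above $b$ are tangent to $L_1^2$ and $L_2^2$ for certain
subspaces $L_1,L_2$ of $\R^k$. By the choice of $Z$, we have $L_1+L_2=\R^k$ and
$\varphi|_{L_2}\neq0$.

Up to translations, the map $W\to A$ given by $(x,w)\mapsto x+pw$ is a
surjective homomorphism with connected kernel followed by an isogeny. Since
$\pi$ is primitive and Galois, $Y\times_AW$ is normal and geometrically
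irreducible. Comparing dimensions, we get $Z=Y\times_AW$.

Adjoining a torsion point of $W$ to $K$ and $K_0$ replaces $B$ by a finite
\'etale cover, over which the cover $Z\to W$ has a model pulled back from
$\cY$. By Lemma~\ref{stable}, we may apply Proposition~\ref{dense} to
$\Sigma_p\cap Z$, at a point above $b$. It follows that the triples $(y,x,w)$
of the kind considered in Lemma~\ref{hexagon} are dense in
$\cY_b\times_{\cA_b}W_b$.

Regularity of a hexagon is an open condition, and the element of $G$ that
carries the starting point of its lift to the endpoint is locally constant. So
the conclusion of Lemma~\ref{hexagon} holds for every regular hexagon that
comes from a point $(x,w)\in W_b$, and for \emph{every} $y$ above $x+pw$. The
monodromy of such a hexagon therefore lies in all conjugates of $H$, so it is
trivial on $\cY_b/H_0$. Lemma~\ref{corner} finishes the proof.
\end{proof}

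\section{Disjointness}\label{disjointness}

In this section we combine covers attached to different elliptic curves. We
begin with a standard consequence of strong approximation.

\begin{lem}\label{monodromy}
Suppose that $A$ has no isotrivial factor.
\begin{enumerate}
\item[(a)] If an elliptic curve $E$ is a quotient of $A$, then
$\Gal(K(A_\tors)/K(E_\tors))$ is topologically finitely generated.
\item[(b)] If $A$ is a product of $r$ elliptic curves that are pairwise
non-isogenous over $\Kbar$, then $\Gal(K(A_\tors)/K)$ is open in
$\SL_2(\widehat\Z)^r$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\Gal(K(A_\tors)/K)$ is the closure of the monodromy group acting on
$H_1(\cA_b,\widehat\Z)$. We are free to pass to subgroups of finite index. By
\cite[4.2.9]{Deligne}, we may assume that the Zariski closure of the monodromy
group is connected and semisimple. Let $\bG$ be its simply connected cover. We
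may also assume that the monodromy group is the image of a finitely generated,
Zariski dense subgroup of $\bG(\Q)$ with compact closure $\Lambda$ in
$\bG(\Af)$. The strong approximation theorem \cite{Nori,Weisfeiler} states that
such a closure is open.

In case (a) we have $\bG=\SL_2\times\bG'$, where the first projection gives the
action on $E_\tors$. The group $\Lambda$ has an open subgroup of the form
$\Lambda_1\times\Lambda'$. This subgroup is topologically finitely generated,
and hence so is $\Lambda'$. Finally, $\Lambda'$ has finite index in
$\Lambda\cap\bG'(\Af)$, which maps onto the Galois group in question.

In case (b) it suffices to see that the Zariski closure is $\SL_2^r$. If it is
not, then by Goursat's lemma two of the curves have isomorphic rational
monodromy representations. The invariant homomorphisms between them form a
line. By the theorem of the fixed part this line has Hodge type $(0,0)$, so the
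two curves are isogenous.
\end{proof}

\begin{prop}\label{product}
Let $A=A_0\times E_1^{k_1}\times\dots\times E_r^{k_r}$ have no isotrivial
factor, where the $E_i$ are elliptic curves that are pairwise non-isogenous
over $\Kbar$. For $1\leq i\leq r$, let $Y_i\to E_i^{k_i}$ be a primitive Galois
cover with group $G_i$, branched only along torsion cosets. Then the fiber of
\[
A_0\times Y_1\times\dots\times Y_r\to A
\]
above $t$ has Galois group $G_1\times\dots\times G_r$ over $K(A_\tors)$, for
all torsion points $t$ outside a proper closed subset of $A$.
\end{prop}

\begin{proof}
Put $L=K(A_\tors)$ and $E=E_1$. We first observe that the last assertion of
Proposition~\ref{power-prop} holds over $L$. By Lemma~\ref{monodromy}(a), the
extension $L/K(E_\tors)$ has finitely many subextensions of degree at most
$|G|$. They all lie in $K'(E_\tors)$ for some finite extension $K'$ of $K$. By
Proposition~\ref{power-prop} over $K'$, for torsion points outside a proper
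closed subset the splitting field of the fiber over $K(E_\tors)$ has group $G$
and is linearly disjoint from $K'(E_\tors)$. It is then linearly disjoint from
$L$.

For a torsion point $t_i\in E_i^{k_i}$, let $F_i(t_i)$ be the splitting field
over $L$ of the fiber of $Y_i$. Apply the observation to the cover
$Y_1\times Y_1\to E^{2k_1}$, and use Raynaud's theorem. We obtain a finite set
$\Psi$ of nonzero pairs $(\alpha,\beta)\in\Z^{k_1}\times\Z^{k_1}$ with the
following property: if
\begin{equation}\label{avoid}
\alpha(t_1)+\beta(t_1')\neq0\quad\text{for all }(\alpha,\beta)\in\Psi,
\end{equation}
then $F_1(t_1)$ and $F_1(t_1')$ have group $G_1$ and are linearly disjoint over
$L$.

Let $t=(t_0,\dots,t_r)$ be torsion, and let $F=F_2(t_2)\cdots F_r(t_r)$. Let
$\Delta\subseteq\Gal(\Kbar/K)$ be the subgroup that fixes the torsion of
$E_2,\dots,E_r$. It preserves $L$ and $F$, and the number of fields between
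them is bounded independently of $t$. So the stabilizer $\Delta_t$ of
$F_1(t_1)\cap F$ has bounded index in $\Delta$. By Lemma~\ref{monodromy}(b), it
acts on $E_\tors$ through a subgroup of bounded index in $\SL_2(\widehat\Z)$.

Take $t$ outside a proper closed subset, so that every nonzero $\alpha$ or
$\beta$ occurring in $\Psi$ sends $t_1$ to a point of large order. If
$\beta\neq0$, then $\beta(t_1)$ has a large orbit under $\Delta_t$, and so only
a small proportion of the $\sigma\in\Delta_t$ satisfy
$\alpha(t_1)+\beta(\sigma t_1)=0$. If $\beta=0$, then none do. Hence
\eqref{avoid} holds with $t_1'=\sigma t_1$ for some $\sigma\in\Delta_t$. It
follows that $F_1(t_1)$ has group $G_1$, and that
\[
F_1(t_1)\cap F=\sigma\bigl(F_1(t_1)\cap F\bigr)
\subseteq F_1(t_1)\cap F_1(\sigma t_1)=L.
\]
The same argument applies to each of the other indices.
\end{proof}

\section{Proof of Main Theorems}\label{proofs}

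\begin{proof}[Proof of Theorem~\ref{main-theorem}]
We extend $K$ whenever it is convenient. We may also pull $X$ back by an
isogeny onto $A$. Indeed, some component of the pullback again satisfies the
hypothesis, and it is an \'etale cover of $X$. So assume that
\[
A=A_0\times E_1^{k_1}\times\dots\times E_r^{k_r},
\]
where, over $\Kbar$, the elliptic curves $E_i$ are pairwise non-isogenous and
$A_0$ has no quotient of dimension $1$.

Let $Y\to A$ be the Galois closure of $\pi$, and write $X=Y/H$. By hypothesis
$H$ is persistent. Since $H$ contains no nontrivial normal subgroup of the
Galois group, Proposition~\ref{transverse} shows that every component of the
branch locus is a torsion coset. A homomorphism from $A$ onto an elliptic curve
factors through one of the $E_i^{k_i}$. Therefore $\pi$ is \'etale above
\[
A_0\times\prod_{i=1}^r\bigl(E_i^{k_i}\setminus D_i\bigr),
\]
where each $D_i$ is a finite union of torsion cosets of codimension $1$.

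In characteristic $0$, the geometric fundamental group of a product is the
product of the fundamental groups. So $X$ is dominated by a product of Galois
covers of the factors, the first of them \'etale and the others branched only
along the $D_i$. The maximal \'etale subcover of each is an isogeny, and all of
these isogenies are dominated by multiplication by some integer $n$. Pulling
back, we get primitive Galois covers $Y_i\to E_i^{k_i}$ as in
Proposition~\ref{product}, and a finite surjective map
\[
\theta\colon Y'=A_0\times Y_1\times\dots\times Y_r\longrightarrow X
\]
that lies above $[n]\colon A\to A$.

Let $G'=G_1\times\dots\times G_r$. Consider the points $y\in Y'$ above torsion
points such that $\theta(y)$ is defined over $K(A_\tors)$. They are Zariski
dense. By Proposition~\ref{product}, if such a point $y$ lies outside a proper
closed subset, then $gy$ is conjugate to $y$ over $K(A_\tors)$ for every
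$g\in G'$, and so $\theta(gy)=\theta(y)$. Thus $\theta$ is invariant under $G'$
and factors through $Y'/G'=A$. This exhibits $\pi$ as a subcover of $[n]$, so
$\pi$ is \'etale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hit-theorem}]
It suffices to prove the theorem over a finite extension of $K$. Let $Y\to A$
be the Galois closure of $\pi$, with group $G$, and write $X=Y/G_0$. Let $I$ be
the normal subgroup generated by the inertia groups of prime divisors. By
purity, $Y/IG_0$ is an \'etale subcover of $X$, so $IG_0=G$.

If a subgroup $H$ does not contain $I$, then $Y/H\to A$ is ramified, and
Theorem~\ref{main-theorem} shows that $H$ is not persistent. Since $G$ has
finitely many subgroups, we get $H_y\supseteq I$ for all special points $y$
outside a proper closed subset. For these points, the conjugates of $y$ over
$K(A_\tors)$ meet every $G_0$-orbit in the fiber through $y$. This says that
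the corresponding fiber of $X$ is irreducible over $K(A_\tors)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{loci-theorem}]
We may replace $S$ by a dense Zariski open subset. This does not change $\Pi$,
and it removes components from only finitely many of the pairwise disjoint
hypersurfaces $Z_n$. We may also replace $S$ by a connected finite \'etale
Galois cover. Indeed, the source and target of our map for $S$ are the
quotients of those for the cover by the deck group. So assume that $\cE$ has a
level $3$ structure.

Let $K$ be the algebraic closure in $\C(S)$ of the function field of the
modular curve $Y(3)$, and let $E/K$ be the pullback of the universal elliptic
curve. By maximal variation, $P$ induces an embedding $K(E)\subseteq\C(S)$. Let
$X\to E$ be the cover whose function field is the algebraic closure of $K(E)$
in $\C(S)$, and let $X_0\to E$ be its maximal \'etale subcover. Over a finite
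extension of $K$, the map $X_0\to E$ is an isogeny and $X\to X_0$ is primitive.
By Theorem~\ref{hit-theorem}, for large $n$ every closed point of $X_0$ above a
point of order $n$ has exactly one closed point of $X$ above it.

Write $K=\C(B)$ for a curve $B$. After shrinking $B$ and $S$, we have morphisms
\[
S\longrightarrow\cX\longrightarrow\cX_0\longrightarrow\cE_B
\]
over $B$, where $\cE_B$ is an elliptic scheme with generic fiber $E$. The first
is smooth with irreducible fibers onto an open subset, the second is finite and
flat, and the third is finite \'etale. Hence for large $n$, the irreducible
components of $Z_n$ correspond bijectively to the connected components of the
preimage $\cT_n\subset\cX_0$ of the points of order $n$.

The Betti coordinates identify the common universal cover of $\cX_0$ and
$\cE_B$ with $\widetilde B\times\R^2$, and the preimage of $\cT_n$ with
$\widetilde B\times Q_n$. So the components of $\cT_n$ correspond to the orbits
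of $\pi_1(\cX_0)$ on $Q_n$. Since $S\to\cX_0$ is dominant, the image of
$\pi_1(S)$ has finite index in $\pi_1(\cX_0)$. It defines an \'etale subcover
of $X\to X_0$, which must be trivial. Thus $\pi_1(S)\to\pi_1(\cX_0)$ is
surjective, and $\pi_1(\cX_0)$ acts on $\R^2$ through $\Pi$. This gives the
bijection.

Finally, $\pi_1(\cX_0)$ has finite index in $\pi_1(\cE_B)$, whose image in
$\Z^2\rtimes\SL_2(\Z)$ has finite index. So $\Pi$ has finite index. The bound
on the number of components follows because $\Z^2\rtimes\SL_2(\Z)$ acts
transitively on $Q_n$.
\end{proof}

\begin{thebibliography}{CDJLZ22}

\bibitem[BFP23]{BFP}
L.~Bary-Soroker, A.~Fehm, and S.~Petersen, \emph{Ramified covers of abelian
varieties over torsion fields}, J. Reine Angew. Math. \textbf{805} (2023).

\bibitem[BM68]{BM}
H.~Behr and J.~Mennicke, \emph{A presentation of the groups
$\mathrm{PSL}(2,p)$}, Canad. J. Math. \textbf{20} (1968), 1432--1438.

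\bibitem[CDJLZ22]{CDJLZ}
P.~Corvaja, J.~L. Demeio, A.~Javanpeykar, D.~Lombardo, and U.~Zannier,
\emph{On the distribution of rational points on ramified covers of abelian
varieties}, Compos. Math. \textbf{158} (2022), 2109--2155.

\bibitem[CDMZ22]{CDMZ}
P.~Corvaja, J.~L. Demeio, D.~Masser, and U.~Zannier, \emph{On the torsion
values for sections of an elliptic scheme}, J. Reine Angew. Math. \textbf{782}
(2022), 1--41.

\bibitem[Del71]{Deligne}
P.~Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40}
(1971), 5--57.

\bibitem[Dur24]{Duryev}
E.~Duryev, \emph{Teichm\"uller curves in genus two: square-tiled surfaces and
modular curves}, Geom. Topol. \textbf{28} (2024).

\bibitem[DZ07]{DZ}
R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert
irreducibility and invariant sets for polynomial maps)}, Duke Math. J.
\textbf{139} (2007), 527--554.

\bibitem[FMZ18]{FMZ}
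C.~Fuchs, V.~Mantova, and U.~Zannier, \emph{On fewnomials, integral points, and
a toric version of Bertini's theorem}, J. Amer. Math. Soc. \textbf{31} (2018),
107--134.

\bibitem[GH19]{GH}
Z.~Gao and P.~Habegger, \emph{Heights in families of abelian varieties and the
geometric Bogomolov conjecture}, Ann. of Math. (2) \textbf{189} (2019),
527--604.

\bibitem[HL06]{HL}
P.~Hubert and S.~Leli\`evre, \emph{Prime arithmetic Teichm\"uller discs in
$\mathcal H(2)$}, Israel J. Math. \textbf{151} (2006), 281--321.

\bibitem[IMSSS12]{IMSSS}
P.~Ingram, V.~Mah\'e, J.~H. Silverman, K.~E. Stange, and M.~Streng,
\emph{Algebraic divisibility sequences over function fields}, J. Aust. Math.
Soc. \textbf{92} (2012), 99--126.

\bibitem[Noo95]{Noot}
R.~Noot, \emph{Abelian varieties---Galois representation and properties of
ordinary reduction}, Compositio Math. \textbf{97} (1995), 161--171.

\bibitem[Nor87]{Nori}
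M.~V. Nori, \emph{On subgroups of $\mathrm{GL}_n(\mathbb F_p)$}, Invent. Math.
\textbf{88} (1987), 257--275.

\bibitem[Ray83]{Raynaud}
M.~Raynaud, \emph{Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de
torsion}, Arithmetic and Geometry, Vol.~I, Progr. Math., vol.~35, Birkh\"auser,
1983, pp.~327--352.

\bibitem[SUZ97]{SUZ}
L.~Szpiro, E.~Ullmo, and S.~Zhang, \emph{\'Equir\'epartition des petits
points}, Invent. Math. \textbf{127} (1997), 337--347.

\bibitem[UU22]{UU}
D.~Ulmer and G.~Urz\'ua, \emph{Transversality of sections on elliptic surfaces
with applications to elliptic divisibility sequences and geography of
surfaces}, Selecta Math. (N.S.) \textbf{28} (2022).

\bibitem[Wei84]{Weisfeiler}
B.~Weisfeiler, \emph{Strong approximation for Zariski-dense subgroups of
semi-simple algebraic groups}, Ann. of Math. (2) \textbf{120} (1984), 271--315.

\bibitem[Yua08]{Yuan}
X.~Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math.
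\textbf{173} (2008), 603--649.

\bibitem[Zan10]{Zannier}
U.~Zannier, \emph{Hilbert irreducibility above algebraic groups}, Duke Math. J.
\textbf{153} (2010), 397--425.

\end{thebibliography}

\end{document}
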